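\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{The Pass Complexity of Convex LP-Type Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Minimum Enclosing Ball (MEB), Linear Support Vector Machine (SVM) and Linear Programming (LP) problems all ask to minimize a maximum of many convex functions of $d$ variables. \c{C}ekirge, Gay and Woodruff gave linear sketches that solve them to accuracy $\eps$ in $O(d^2\log(1/\eps))$ passes and $\poly(d,\log(1/\eps))$ words, independently of the input size. We reduce the number of passes to $\tO(\sqrt d\log(1/\eps))$, for every problem of this form. The exponent $1/2$ is optimal: in the high accuracy regime, $d^{1/2-\eta}\log(1/\eps)$ passes require $2^{d^{\Omega(1)}}$ bits for each fixed $\eta>0$, even without deletions. For a small number $p$ of passes, we show that the space complexity is $(1/\eps)^{\Theta(d/p)}$. Our algorithm uses only function values. It therefore also minimizes a nonsmooth convex function in $\tO(\sqrt d\log(1/\eps))$ rounds of polynomially many parallel queries, improving on cutting plane methods by a factor of about $\sqrt d$.
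\end{abstract}

\section{Introduction}

In an LP-type problem~\cite{SW92}, the optimum of a large set of constraints is determined by a small subset of them. The standard geometric examples are MEB, hard-margin SVM, LP and semidefinite programming (SDP). When the input is too large to store, an algorithm has to read it several times, and one wants both few passes and little memory.

Linear sketches are well suited to this task. A sketch records a few linear functions of the vector of input multiplicities, so it handles deletions and can be added up across machines. \c{C}ekirge, Gay and Woodruff~\cite{CGW25} studied algorithms that choose a new sketch in every pass, with the aim of making the number of passes and the number of stored words independent of the input size $n$. For $1\le s\le d\log(1/\eps)$, their main theorem gives $O(ds)$ passes and $s(\sqrt d/\eps)^{3d/s}\poly(d,\log(1/\eps))$ words. In polynomial space, by which we mean $\poly(d,\log(1/\eps))$ words, this is $O(d^2\log(1/\eps))$ passes. We determine the right number of passes up to a factor $d^{o(1)}$.

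\subsection{Our Contributions}

A \emph{convex LP-type problem} consists of a finite universe $U$, a known convex body $K\subseteq\R^d$, and a continuous convex function $f_u:K\to[0,1]$ for each $u\in U$. The input is a nonempty multiset $P$ of elements of $U$, and the goal is to minimize
\[
f(x)=\max_{u\in P}f_u(x)
\]
over $K$. We assume $\Ball\subseteq K\subseteq d\Ball$, where $\Ball$ is the Euclidean unit ball. By John's theorem this is only a choice of coordinates. An \emph{$\eps$-solution} is a point $x\in K$ and a number $t$ with $f(x)\le t\le\min f+\eps$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\eps,\beta\in(0,1/2]$. For every convex LP-type problem, a randomized algorithm finds an $\eps$-solution with probability at least $1-\beta$ using
\[
R=O\bigl(\sqrt d\,\log^7 d\,\log(1/\eps)\bigr)
\]
adaptively chosen linear sketches, each consisting of $\poly(d)\log(R/\beta)$ counters. With $S=\poly(d,\log(1/\eps),\log(1/\beta))$, it has the following implementations.
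\begin{itemize}
\item \textbf{Multipass Streaming and Strict Turnstile:} $R$ passes and $S$ words.
\item \textbf{Coordinator and Parallel Computation:} $O(R)$ rounds, in each of which every machine exchanges $S$ words with the coordinating machine.
\end{itemize}
\end{theorem}

All four applications in~\cite{CGW25} are of this form (Appendix~\ref{app:applications}).
\begin{itemize}
\item \textbf{MEB:} a $(1+\eps)$-approximate ball in $\tO(\sqrt d\log(1/\eps))$ passes, after estimating the scale of the input as in~\cite{CGW25}.
\item \textbf{Linear SVM:} a $(1+\eps)$-approximate separator of points that are separable with margin $\gamma$, in $\tO(\sqrt d\log(1/(\eps\gamma)))$ passes.
\item \textbf{Bounded LP:} additive error $\eps$ in the objective and the constraints, in $\tO(\sqrt d\log(1/\eps))$ passes.
\item \textbf{Bounded SDP:} the same guarantee for $d\times d$ matrices, in $\tO(d\log(1/\eps))$ passes.
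\end{itemize}

\begin{table}[ht]
\centering
\caption{Passes in polynomial space. The space in \cite{AKZ19,LSZZZ23} also has $\polylog n$ factors. For SVM the margin is taken to be constant.}
\medskip
\begin{tabular}{lll}
\hline
\textbf{Problem}&\textbf{Ref.}&\textbf{Passes}\\
\hline
MEB, SVM, LP&\cite{AKZ19} (exact)&$O(d\log n)$\\
&\cite{CGW25}&$O(d^2\log(1/\eps))$\\
&cutting planes \cite{V96}&$\tO(d\log(1/\eps))$\\
&\cite{LSZZZ23} (LP)&$\sqrt d\,\log(1/\eps)\polylog n$\\
&Theorem~\ref{thm:main}&$\tO(\sqrt d\log(1/\eps))$\\
&Theorem~\ref{thm:lower} (lower bound)&$d^{1/2-o(1)}\log(1/\eps)$\\
\hline
Bounded SDP&\cite{CGW25}&$O(d^4\log(1/\eps))$\\
&cutting planes \cite{V96}&$\tO(d^2\log(1/\eps))$\\
&Theorem~\ref{thm:main}&$\tO(d\log(1/\eps))$\\
\hline
\end{tabular}
\end{table}

Our lower bounds, stated in Section~\ref{sec:lower}, apply to all streaming algorithms. If $\eps\le1/d$ and $\log\log(1/\eps)\le d^{o(1)}$, they combine with Theorem~\ref{thm:main} to show that the pass complexity of MEB, SVM and LP in polynomial space is
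\[
d^{1/2\pm o(1)}\log(1/\eps).
\]
At the other end of the trade-off, we show that a small number $p$ of passes needs $(1/\eps)^{\Omega(d/p)}$ space, which a grid search attains. The case $p=1$ is the lower bound of~\cite{CGW25}.

The algorithm of Theorem~\ref{thm:main} only compares values of $f$ with thresholds. This has a consequence for Nemirovski's problem of parallel convex optimization~\cite{N94}.

\begin{corollary}\label{cor:oracle}
A convex function $f:\Ball\to[0,1]$ that is continuous and given by a value oracle can be minimized to within $\eps$, with probability $2/3$, in $\tO(\sqrt d\log(1/\eps))$ rounds of $\poly(d,\log(1/\eps))$ queries.
\end{corollary}

For $1$-Lipschitz functions, the best previous bound we know is $\min\{\eps^{-2},d^{1/3}\eps^{-2/3},d\}$ rounds, up to logarithmic factors; see~\cite{JST24}. Bubeck, Jiang, Lee, Li and Sidford~\cite{BJLLS19} obtained the middle term and conjectured that it is optimal. They proved a lower bound of $\widetilde\Omega(\min\{\eps^{-2},\sqrt d\})$. Corollary~\ref{cor:oracle} refutes the conjecture. Together with subgradient descent, it shows that their lower bound is tight up to logarithmic factors whenever $\eps\ge1/\poly(d)$.

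The results have some limits. Theorem~\ref{thm:main} needs convexity, so it does not cover every abstract LP-type problem allowed in~\cite{CGW25}. Its polynomial space bound has high degree, and with $k$ machines the coordinator's load is $kS$, whereas the dependence on $k$ in~\cite{CGW25} is additive. Our hard instances have $\exp(d^{\Omega(1)})$ points, so fewer passes may suffice for short streams. We leave open the factor $d^{o(1)}$ and the trade-off between subexponential and exponential space.

\subsection{Related Work}

Multipass LP was studied by Chan and Chen~\cite{CC07}, Guha and McGregor~\cite{GM08}, and Assadi, Karpov and Zhang~\cite{AKZ19}. Their lower bounds concern exact LP in constant dimension. We borrow from them the idea of nesting instances at decreasing scales. The algorithms of~\cite{AKZ19,CGW25} are based on Clarkson's reweighting method~\cite{C95}. A cutting plane method that finds one cut per pass gives the best previous bound we know that is independent of $n$.

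Liu, Song, Zhang, Zhang and Zhou~\cite{LSZZZ23} reach $\sqrt d$ passes for LP, in much less space than we use, by streaming the Lee--Sidford interior point method~\cite{LS14}. Van den Brand, Song and Weng~\cite{BSW26} do so for flows. These bounds contain powers of $\log n$. Snapping the input to a net does not remove them, since the net has $\log n\approx d\log(1/\eps)$. For MEB, $O(1/\eps)$ passes suffice in any dimension~\cite{BC03}, and the best one-pass approximation ratio was recently determined in~\cite{GHM26}.

Gaussian smoothing was used for parallel optimization in~\cite{DBW12,BJLLS19,JST24}, with a fixed spherical covariance. Part (a) of Lemma~\ref{lem:smooth} is a variant of the Hessian stability lemma of Jambulapati, Sidford and Tian~\cite{JST24}. We adapt the covariance, and aim at the optimality condition of Gaussian variational inference~\cite{CB13}. Controlling a maximum error through a smooth potential is familiar from interior point methods~\cite{LS14,CLS19}, and an extension like that of Lemma~\ref{lem:surrogate} appears in bandit optimization~\cite{FHLM24}. Our lower bound goes through a version of the promise convex set disjointness problem of Braverman, Kol, Moran and Saxena~\cite{BKMS21}, who studied its total communication.

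\section{Preliminaries}

\paragraph{Notation}
We write $|\cdot|$ for the Euclidean norm. For matrices, $\|\cdot\|_r$ is the Schatten $r$-norm, $\|\cdot\|_F=\|\cdot\|_2$, $\|\cdot\|$ is the operator norm, and $\ip AB=\tr A^TB$. The vector $g$ is always a standard Gaussian in $\R^d$. The notation $\tO$ hides powers of $\log d$. We assume that $d$ exceeds a large absolute constant; for upper bounds this can be arranged by adding dummy coordinates. As in~\cite{CGW25}, a word holds an element of $U$ or a counter of $O(\log n)$ bits. We do not charge for the workspace needed to test whether $x\in K$ or $f_u(x)\le t$, which is polynomial in all our applications.

\paragraph{Threshold Queries}
Set $f=+\infty$ outside $K$. A \emph{threshold query} $(x,t)$ asks whether $f(x)\le t$. If $v_u\ge0$ is the multiplicity of $u$ in $P$ and $x\in K$, the answer is yes exactly when
\begin{equation}\label{eq:counter}
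\sum_{u\in U}v_u\,\mathbf 1[f_u(x)>t]=0 .
\end{equation}
Thus a \emph{round} of nonadaptive threshold queries is a linear sketch with one counter per query.

\paragraph{Frames}
A \emph{frame of gap $\Gamma$} is an ellipsoid $x_0+A\Ball$ and a number $t$ such that
\[
x_0+A\Ball\subseteq\{f\le t\}\subseteq x_0+d^2A\Ball,\qquad \min f\ge t-\Gamma .
\]
The unit ball with $t=1$ is a frame of gap $1$, and a frame of gap $\eps$ gives the $\eps$-solution $(x_0,t)$. Given a frame, we work with $F(y)=(f(x_0+Ay)-t)/\Gamma$ and $F^*=\min F$. They satisfy
\begin{equation}\label{eq:frame}
\Ball\subseteq\{F\le0\}\subseteq d^2\Ball,\qquad -1\le F^*\le0 .
\end{equation}

\paragraph{Pointer Chasing}
Alice and Bob hold functions $\pi_A,\pi_B:[N]\to[N]$. Let $a_0=1$, and let $a_{j+1}$ be $\pi_A(a_j)$ for even $j$ and $\pi_B(a_j)$ for odd $j$.

\begin{theorem}[Nisan and Wigderson~\cite{NW93}; see also~\cite{Y20}]\label{thm:pc}
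Every randomized protocol that computes the parity of $a_r$ with probability $2/3$ using fewer than $r-1$ messages communicates $\Omega(N/r^2)-O(r\log N)$ bits.
\end{theorem}

\section{Algorithm}\label{sec:algorithm}

The algorithm consists of $\lceil\log_2(1/\eps)\rceil$ phases, each of which halves the gap.

\begin{lemma}\label{lem:phase}
Given a frame of gap $\Gamma$, one can find a frame of gap $\Gamma/2$ with probability $1-\beta$ in $O(\sqrt d\log^7d)$ rounds of $\poly(d)\log(1/\beta)$ threshold queries.
\end{lemma}

Theorem~\ref{thm:main} and Corollary~\ref{cor:oracle} follow by a union bound over the phases. We describe a phase here and prove the lemma in Appendix~\ref{app:algorithm}.

\subsection{Balancing a Gaussian}

We first replace $F$ by a finite convex function $G$ with the same minimum value and polynomially bounded slopes. For a point $x$ and a $d\times d$ matrix $B$, define
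\begin{equation}\label{eq:defs}
\phi(x,B)=\E\,G(x+Bg),\qquad \psi(B)=\min_x\phi(x,B),\qquad W(B)=B^T\nabla\psi(B),
\end{equation}
and let $x(B)$ be the minimizer. Both $\phi$ and $\psi$ are convex. Since $\psi(0)=\min G$, convexity gives
\begin{equation}\label{eq:gap}
\psi(B)\le\min G+\tr W(B).
\end{equation}
We keep $W(B)$ within $T/4$ of $TI$ in operator norm while lowering the temperature $T$. The upper bound on $W(B)$ certifies a gap of $O(dT)$. The lower bound makes $\phi(\cdot,B)$ well conditioned near $x(B)$, so an approximation to $x(B)$ can be refined in $O(\log d)$ rounds.

Lowering $T$ by a constant factor disturbs all $d$ eigenvalues of $W(B)/T$. We restore them by steps $B\gets B(I+sH)$, where $H$ is a descent direction for a high Schatten norm of $W(B)/T-I$ and $\|sH\|_F\le1/\polylog d$. The main estimate is that $\psi$ is smooth with respect to the Schatten $4/3$-norm. By duality, this controls the change in $W(B)$ in the Schatten $4$-norm. That is exactly what is needed to show that $\tO(\sqrt d)$ steps suffice.

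\subsection{Following the Center}

During one such step, $x(B)$ can move by about $d^{1/4}$ standard deviations. This is far outside the region that samples from the current Gaussian describe. However, as long as $\psi$ is nearly linear along the segment $B(I+sH)$, joint convexity of $\phi$ forces $x(B)$ to stay close to a straight line. We can therefore double $s$ repeatedly and predict the new center by extrapolation. If $\psi$ stops being nearly linear, we end the step early. In that case $W(B)$ has already moved far enough in the desired direction.

\subsection{Using More Space}

With exponential space, a standard grid search reduces the gap by a large factor in each round.

\begin{proposition}\label{prop:grid}
For every $p\ge1$, an $\eps$-solution can be found deterministically in $p$ rounds of $O(d^3\eps^{-1/p})^{d+1}$ threshold queries.
\end{proposition}

For $s\le\log(1/\eps)/\log d$, this achieves the space bound of~\cite{CGW25} in $O(s)$ passes. For larger $s$, Theorem~\ref{thm:main} uses $\tO(\sqrt d\,s)$ passes. Hence, for convex problems, the bound $O(ds)$ is improved over the whole range of $s$.

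\section{Lower Bound}\label{sec:lower}

In both theorems below, the algorithm reads an insertion-only stream and must succeed with probability $2/3$. The problem can be any of $(1+\eps)$-approximate MEB, $(1+\eps)$-approximate SVM with constant margin, and bounded LP with additive error $\eps$, in $\R^d$. Input coordinates have $O(\log(d/\eps))$ bits.

\begin{theorem}\label{thm:lower}
For every $\eta>0$ there is $c>0$ such that, for all large $d$ and all $\eps$ with $2^{-2^{d^c}}\le\eps\le1/d$, every algorithm with at most $d^{1/2-\eta}\log(1/\eps)$ passes uses at least $2^{d^c}$ bits.
\end{theorem}

\begin{theorem}\label{thm:fewpasses}
There is $c>0$ such that, for all large $d$, all $\eps\le1/d$ and $1\le p\le c\log(1/\eps)/\log(d\log(1/\eps))$, every $p$-pass algorithm uses $(1/\eps)^{\Omega(d/p)}$ bits.
\end{theorem}

We reduce from pointer chasing. Each player inserts one unit vector for every pointer sequence that is consistent with that player's function and ends at an odd pointer. If the true sequence ends at an odd pointer, the stream contains two antipodal vectors. Otherwise all the vectors lie in a spherical cap smaller than a hemisphere.

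The difficulty is to fit $b$ steps into about $b^2$ dimensions. The direct approach encodes pointers by nearly orthogonal vectors. Its errors add up over the $b$ steps, so it needs inner products of order $1/b$ and dimension about $b^3$. We arrange the steps in a tree, and use Reed--Solomon codes to select the coordinates that each subtree occupies. Two sequences that have diverged then share coordinates in only a few steps. The proofs are in Appendix~\ref{app:lower}.

\begin{thebibliography}{99}\small
\bibitem{AKZ19} S.~Assadi, N.~Karpov and Q.~Zhang. Distributed and streaming linear programming in low dimensions. PODS, 2019.
\bibitem{BC03} M.~B\u{a}doiu and K.~L. Clarkson. Smaller core-sets for balls. SODA, 2003.
\bibitem{BSW26} J.~van den Brand, Z.~Song and A.~Weng. Computing flows in subquadratic space. arXiv:2605.09547, 2026.
\bibitem{BKMS21} M.~Braverman, G.~Kol, S.~Moran and R.~R. Saxena. Convex set disjointness, distributed learning of halfspaces, and LP feasibility. arXiv:1909.03547, 2019.
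\bibitem{BJLLS19} S.~Bubeck, Q.~Jiang, Y.~T. Lee, Y.~Li and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS, 2019.
\bibitem{CGW25} N.~E. \c{C}ekirge, W.~Gay and D.~P. Woodruff. Multipass linear sketches for geometric LP-type problems. arXiv:2507.11484, 2025.
\bibitem{CB13} E.~Challis and D.~Barber. Gaussian Kullback--Leibler approximate inference. J. Mach. Learn. Res. 14, 2013.
\bibitem{CC07} T.~M. Chan and E.~Y. Chen. Multi-pass geometric algorithms. Discrete Comput. Geom. 37, 2007.
\bibitem{C95} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM 42, 1995.
\bibitem{CLS19} M.~B. Cohen, Y.~T. Lee and Z.~Song. Solving linear programs in the current matrix multiplication time. STOC, 2019.
\bibitem{DBW12} J.~C. Duchi, P.~L. Bartlett and M.~J. Wainwright. Randomized smoothing for stochastic optimization. SIAM J. Optim. 22, 2012.
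\bibitem{FHLM24} H.~Fokkema, D.~van der Hoeven, T.~Lattimore and J.~J. Mayo. Online Newton method for bandit convex optimisation. COLT, 2024.
\bibitem{GHM26} J.~Giliberti, M.~Hajiaghayi and M.~Monemizadeh. Minimum enclosing balls in high dimensions: optimal approximation across models. arXiv:2612.12054, 2026.
\bibitem{GM08} S.~Guha and A.~McGregor. Tight lower bounds for multi-pass stream computation via pass elimination. ICALP, 2008.
\bibitem{JST24} A.~Jambulapati, A.~Sidford and K.~Tian. Closing the computational-query depth gap in parallel stochastic convex optimization. COLT, 2024.
\bibitem{LS14} Y.~T. Lee and A.~Sidford. Path finding methods for linear programming. FOCS, 2014.
\bibitem{LSZZZ23} S.~C. Liu, Z.~Song, H.~Zhang, L.~Zhang and T.~Zhou. Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. ICALP, 2023.
\bibitem{N94} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. J. Complexity 10, 1994.
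\bibitem{NW93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. SIAM J. Comput. 22, 1993.
\bibitem{SW92} M.~Sharir and E.~Welzl. A combinatorial bound for linear programming and related problems. STACS, 1992.
\bibitem{V96} P.~M. Vaidya. A new algorithm for minimizing convex functions over convex sets. Math. Program. 73, 1996.
\bibitem{Y20} A.~Yehudayoff. Pointer chasing via triangular discrimination. Combin. Probab. Comput. 29, 2020.
\end{thebibliography}

\appendix

\section{Algorithm Specifics}\label{app:algorithm}

Throughout this appendix, $F$ satisfies~\eqref{eq:frame}.

\subsection{The Surrogate Function}

Define
\[
\widetilde F(y)=\inf_{\tau\ge1}\bigl[\tau F(y/\tau)+9(\tau-1)\bigr],\qquad G(y)=\widetilde F(y)+\max\{0,|y|^2-d^4\}.
\]

\begin{lemma}\label{lem:surrogate}
\begin{enumerate}
\item[(a)] $\widetilde F$ is convex and $9$-Lipschitz, $\min G=F^*$, and $G\le F$ on $\{F\le0\}$.
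\item[(b)] If $G(y)<1$, then $F(4y/5)\le\frac45G(y)$.
\item[(c)] If $|y|\le\poly(d)$, one round of $\poly(d)$ threshold queries determines $G(y)$ to any prescribed accuracy $1/\poly(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bracket is jointly convex in $(y,\tau)$, so $\widetilde F$ is convex. The bracket is at least $F^*+8(\tau-1)$, and equals $F(y)$ at $\tau=1$. Thus $F^*\le\widetilde F\le F$. Taking $\tau=\max\{1,|y|\}$ gives $\widetilde F(y)\le9|y|$, and a convex function with this growth is $9$-Lipschitz. Since $G\ge\widetilde F$, with equality on $d^2\Ball$, part (a) follows.

Because $F(0)\le0$, the function $\tau\mapsto\tau F(y/\tau)$ is nonincreasing. A bracket of value below $1$ has $\tau\le5/4$, and so is at least $\frac54F(4y/5)$. This proves (b).

For (c), only $\tau\le2+2|y|$ and values $F(y/\tau)\in[-1,9|y|+1]$ matter. Rounding $\tau$ up by $\xi$ increases the bracket by at most $9\xi$. It therefore suffices to query a fine grid of values of $\tau$ against a fine grid of thresholds.
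\end{proof}

Define $\phi$, $\psi$, $x(B)$ and $W(B)$ by~\eqref{eq:defs}. For invertible $B$ the function $\phi$ is smooth, and $M(x,B)=\nabla_x^2\phi(x,B)$ is positive definite, so $x(B)$ is unique. Gaussian integration by parts gives $\nabla_B\phi=M(x,B)B$. The convex function $\psi$ is bounded above by $\phi(x(B),\cdot)$, with equality at $B$. Hence it is differentiable at $B$, and
\[
W(B)=B^TM(x(B),B)\,B
\]
is symmetric.

\paragraph{Local coordinates}
The temperature always satisfies $1/(300d)\le T\le2d^{10}$. To pass to \emph{local coordinates at $(B,T)$} means to replace $G$ by $h(y)=G(x(B)+By)/T$. This turns $B$, $x(B)$ and $T$ into $I$, $0$ and $1$. Any other matrix $B'$ becomes $B^{-1}B'$, and $W(B')/T$ is unchanged.

Suppose $\|W(B)\|\le2T$. We have $G(y)\ge|y|^2-d^4-1$, so~\eqref{eq:gap} gives $|x(B)|^2+\|B\|_F^2\le5d^{11}$. As $|\nabla G(y)|\le2|y|+9$, it follows that
\begin{equation}\label{eq:tame}
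|h(0)|\le d^{13},\qquad|\nabla h(y)|\le d^{13}(1+|y|).
\end{equation}

\subsection{Smoothness}

\begin{lemma}\label{lem:smooth}
There is $L=\Theta(\log^3d)$ with the following property. If $\|W(B)\|\le2T$, then in local coordinates at $(B,T)$:
\begin{enumerate}
\item[(a)] $\|M(v,I)-W(I)\|\le L|v|$ for all $|v|\le1/L$;
\item[(b)] $\psi(I+Z)\le\phi(0,I+Z)\le\psi(I)+\ip{W(I)}{Z}+L\|Z\|_{4/3}^2$ for all $\|Z\|_F\le1/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The estimates to be proved for $M$ and $\phi$ involve only Gaussian integrals of $h$. We may therefore convolve $h$ with a narrow Gaussian, argue for the resulting smooth function, and pass to the limit.

We first show that, for some $\ell=\Theta(\log d)$,
\begin{equation}\label{eq:chaos}
\bigl\|\E[\nabla^2h(v+Ag)\,\pi(g)]\bigr\|\le\ell\,(1+\|M(v,A)\|)\,\|\pi\|_{L^2}
\end{equation}
whenever $|v|\le1$, $\|A-I\|\le1/2$, and $\pi$ is a polynomial of degree at most two. Assume $\|\pi\|_{L^2}=1$. Diagonalizing the quadratic part of $\pi$ shows that $\E e^{\pm4c\pi}=O(1)$ for a small absolute constant $c$. Fix a unit vector $u$, and put $m(g)=u^T\nabla^2h(v+Ag)u\ge0$ and $w=A^{-1}u$. Integrating by parts in the direction $w$,
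\[
\E[m\,e^{\pm c\pi}]=\E\bigl[\ip{u}{\nabla h(v+Ag)}\,(\ip wg\mp c\,\partial_w\pi)\,e^{\pm c\pi}\bigr]\le d^{14}.
\]
The last step is H\"older's inequality: by~\eqref{eq:tame} the first factor has $L^2$ norm $O(d^{13.5})$, and the other two have $L^4$ norm $O(1)$. Now $c|\pi|\le14\ln d+d^{-14}(e^{c\pi}+e^{-c\pi})$. Multiplying by $m$ and taking expectations gives $c\,\E[m|\pi|]\le14\ln d\,\|M(v,A)\|+2$, which proves~\eqref{eq:chaos}.

If $(v,A)$ moves with velocity $(\dot v,\dot A)$, then $\dot M=\E[\nabla^2h(v+Ag)\pi(g)]$, where
\[
\pi(g)=\ip{g}{A^{-1}(\dot v+\dot Ag)}-\tr(A^{-1}\dot A),\qquad\|\pi\|_{L^2}\le3(|\dot v|+\|\dot A\|_F).
\]
By~\eqref{eq:chaos} and Gr\"onwall's inequality, on the region $|v|+\|A-I\|_F\le1/(12\ell)$ we have
\begin{equation}\label{eq:mdot}
\|M\|\le3,\qquad\|\dot M\|\le12\ell\,(|\dot v|+\|\dot A\|_F).
\end{equation}
This gives (a) for any $L\ge12\ell$.

For $(0,A)$ in this region, let $Q(Y)$ be the second derivative of $\phi(0,\cdot)$ at $A$ in the direction $Y$. Since $\nabla_A\phi=MA$, \eqref{eq:mdot} gives
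\[
Q(Y)=\ip{\dot MA}{Y}+\ip{MY}{Y}\le18\ell\|Y\|_F\|Y\|_1+3\|Y\|_F^2\le21\ell\|Y\|_F\|Y\|_1 .
\]
Sort the singular values of $Z$ in decreasing order. Write $Z=\sum_jY_j$, where $Y_j$ is the part of the singular value decomposition with indices $2^j\le i<2^{j+1}$. These singular values are at most $2^{-3j/4}\|Z\|_{4/3}$, so $\|Y_j\|_F\|Y_j\|_1\le\|Z\|_{4/3}^2$. By convexity $Q$ is positive semidefinite, so $\sqrt Q$ satisfies the triangle inequality. Hence $Q(Z)\le L\|Z\|_{4/3}^2$ with $L=21\ell(1+\log_2d)^2$. Taylor's theorem gives (b).
\end{proof}

We now fix the parameters. Let $q$ be an even integer in $[\log_2d+2,\log_2d+4]$, so that $\|\cdot\|\le\|\cdot\|_q\le2\|\cdot\|$. Let $\delta$ be a power of two and let $\zeta$ be given by
\[
\frac1{1000qL}\le\delta\le\frac1{500qL},\qquad\zeta=d^{-2}.
\]
Call $x$ a \emph{$\rho$-center} of $B$ if $|B^{-1}(x-x(B))|\le\rho$.

\begin{lemma}\label{lem:recenter}
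Suppose $\|W(B)/T-I\|\le1/3$.
\begin{enumerate}
\item[(a)] If $\phi(x,B)\le\psi(B)+\delta^2T$, then $x$ is a $2\delta$-center of $B$.
\item[(b)] Given a $6\delta$-center, a procedure \textsc{Recenter} finds a $\zeta$-center and a symmetric estimate of $W(B)/T$ with error at most $2L\zeta$ in operator norm. With failure probability $\beta'$, it uses $O(\log d)$ rounds of $\poly(d)\log(1/\beta')$ queries.
\end{enumerate}
\end{lemma}

\begin{proof}
Use local coordinates. By Lemma~\ref{lem:smooth}(a), $\frac12I\preceq M(v,I)\preceq\frac32I$ for $|v|\le1/(6L)$. By convexity, $\phi(v,I)-\psi(I)\ge\frac14\min\{|v|,1/(6L)\}^2$ for every $v$. This gives (a).

For (b), we use
\[
\nabla_v\phi(v,I)=\E[h(v+g)g],\qquad M(v,I)=\E[h(v+g)(gg^T-I)].
\]
By~\eqref{eq:tame}, truncating to $|g|\le d$ changes these by an exponentially small amount and leaves integrands bounded by $\poly(d)$. By Lemma~\ref{lem:surrogate}(c) and Hoeffding's inequality, one round estimates both to within $\zeta/4$. This requires only the current point, $B$ and $T$, and not $x(B)$.

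Subtract the estimated gradient from $v$. By the Hessian bounds, the new point has norm at most $|v|/2+\zeta/4$. After $O(\log d)$ such steps $|v|\le\zeta$. The estimate of $M(v,I)$ is then within $L\zeta+\zeta/4$ of $W(I)$.
\end{proof}

A phase makes $\poly(d)$ calls to \textsc{Recenter}. We take $\beta'=\beta/\poly(d)$, and assume from now on that every call whose hypotheses hold succeeds. Any other call is cut off if it exceeds the same budget, and may return anything.

\subsection{Moving Along a Line}

Suppose $\|W(B)/T-I\|\le1/4$, and use local coordinates at $(B,T)$. Let $H$ be symmetric with $1/2\le\|H\|_F\le1$. Put
\[
B_s=I+sH,\qquad\chi(s)=\psi(B_s),\qquad D(s)=s\,(\chi'(s)-\chi'(0)),\qquad V_s=W(B_s)-W(I).
\]
The function $\chi$ is convex, so $D$ is nonnegative and nondecreasing on $[0,\delta]$.

\begin{lemma}\label{lem:change}
If $0<s\le\delta$ and $D(s)\le\delta^2$, then
\[
\ip{H}{V_s}\ge\frac{D(s)}s+\frac s8,\qquad\|V_s\|_4^2\le8L\delta\ip{H}{V_s},\qquad\|V_s\|_4\le\frac1{10q}.
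\]
In particular, $\|W(B_s)-I\|\le1/3$.
\end{lemma}

\begin{proof}
Write $W=W(I)$, $D=D(s)$ and $E=\nabla\psi(B_s)-W$. For $\|Z\|_F\le1/L$, convexity at $B_s$ and Lemma~\ref{lem:smooth}(b) give
\[
\chi(s)+\ip{W+E}{Z-sH}\le\psi(I+Z)\le\chi(0)+\ip WZ+L\|Z\|_{4/3}^2 .
\]
Since $\chi(0)-\chi(s)+s\chi'(s)\le D$, we obtain $\ip EZ\le D+L\|Z\|_{4/3}^2$. Choose $Z$ with $\ip EZ=\|E\|_4\|Z\|_{4/3}$ and $\|Z\|_{4/3}=\sqrt{D/L}$, or let $Z\to0$ if $D=0$. This is allowed because $\|Z\|_F\le\|Z\|_{4/3}\le1/L$. It yields
\[
\|E\|_4\le2\sqrt{LD}\le1/4 .
\]
Now $V_s=(I+sH)(W+E)-W=E+sH(W+E)$, and $\|W+E-I\|\le1/2$. Therefore
\[
\ip{H}{V_s}=D/s+s\tr\bigl(H^2(W+E)\bigr)\ge D/s+s/8
\]
and
\[
\|V_s\|_4^2\le\bigl(2\sqrt{LD}+\tfrac32s\bigr)^2\le8L\,(D+s^2/8).
\]
The last expression is at most both $8Ls\ip{H}{V_s}$ and $9L\delta^2$.
\end{proof}

\begin{lemma}\label{lem:line}
Given a $\zeta$-center of $B$, a procedure \textsc{LineSearch} finds, in $O(\log^2d)$ rounds, a number $s\in(0,\delta]$ and a $\zeta$-center of $B_s$ such that $D(s)\le\delta^2$ and $\ip{H}{V_s}\ge\delta/8$.
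\end{lemma}

\begin{proof}
Let $m=2^{\lceil\log_2d\rceil}$, $\sigma=\delta/m$ and $s_i=i\sigma$. Let $\hat x_0$ be the given center. For $1\le i\le m$, obtain $\hat x_i$ by calling \textsc{Recenter} for $B_{s_i}$. Call $1$ starts from $\hat x_0$. Call $i\ge2$ starts from the extrapolated point
\[
\hat x_0+\frac{i}{i'}(\hat x_{i'}-\hat x_0),\qquad i'=\lceil i/2\rceil .
\]
The calls form a tree of depth $O(\log d)$, and calls at the same depth run in parallel.

\emph{Every call with $D(s_i)\le\delta^2$ is valid.} Write $x_s=x(B_s)$, so $x_0=0$. By Lemma~\ref{lem:change} and monotonicity of $D$, Lemma~\ref{lem:recenter} applies to $B_s$ for every $s\le s_i$. It remains to check the starting points. For $i=1$, Lemma~\ref{lem:smooth}(b) and $\|H\|_{4/3}^2\le\sqrt d$ give
\[
\phi(0,B_\sigma)\le\chi(0)+\sigma\chi'(0)+L\sqrt d\,\sigma^2\le\chi(\sigma)+\delta^2 .
\]
Thus $0$ is a $2\delta$-center of $B_\sigma$, and $\hat x_0$ is a $6\delta$-center. For $i\ge2$, put $s=s_i$ and $\theta=i'/i\in[1/2,1)$. By joint convexity of $\phi$,
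\[
\phi(\theta x_s,B_{\theta s})\le(1-\theta)\chi(0)+\theta\chi(s)\le\chi(\theta s)+D(s),
\]
where we used $\chi(s)\le\chi(0)+s\chi'(s)$ and $\chi(\theta s)\ge\chi(0)+\theta s\chi'(0)$. So $\theta x_s$ is a $2\delta$-center of $B_{\theta s}$, which implies $|x_s-x_{\theta s}/\theta|\le5\delta$. By induction, the extrapolated point is within $O(\zeta)$ of $x_{\theta s}/\theta$. It is therefore a $6\delta$-center of $B_s$.

\emph{The function $D$ does not jump.} Suppose $s=s_i$ with $0\le i<m$ and $D(s)\le\delta^2$. Apply Lemma~\ref{lem:smooth}(b) at $B_s$, with $Z=2\sigma B_s^{-1}H$. This gives $\chi(s+2\sigma)\le\chi(s)+2\sigma\chi'(s)+5L\sqrt d\,\sigma^2$. By convexity,
\[
\sigma\chi'(s+\sigma)\le\chi(s+2\sigma)-\chi(s+\sigma)\le\sigma\chi'(s)+5L\sqrt d\,\sigma^2 .
\]
Consequently
\begin{equation}\label{eq:nojump}
D(s_{i+1})\le2D(s_i)+5L\delta^2/\sqrt d\le2D(s_i)+\delta^2/4 .
\end{equation}

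\emph{Choice of $s$.} We have $\chi'(s)=\ip{B_s^{-1}W(B_s)}{H}$. After one more call to estimate $W(I)$, each valid call therefore estimates $D(s_i)$ with error $O(\sqrt d\,L\zeta)\le\delta^2/8$. Return the first $s_i$ whose estimate is at least $\delta^2/4$, or $s_m=\delta$ if there is none. A valid call with a smaller estimate has $D(s_i)\le3\delta^2/8$, and then $D(s_{i+1})\le\delta^2$ by~\eqref{eq:nojump}. By induction from $D(0)=0$, all calls up to and including the returned one are valid, and $D(s)\le\delta^2$. Moreover $D(s)\ge\delta^2/8$ or $s=\delta$. In both cases Lemma~\ref{lem:change} gives $\ip{H}{V_s}\ge\delta/8$.
\end{proof}

\subsection{Algorithm Iteration Count}

A phase runs the following loop, where $X=W(B)/T-I$.

\begin{center}
\fbox{\begin{minipage}{0.92\linewidth}
\textbf{Algorithm 1.} Start with $B=d^5I$, $T=2d^{10}$ and $\hat x=0$. Repeat:
\begin{enumerate}
\item Call \textsc{Recenter} to get a symmetric $Y$ with $\|Y-X\|_q\le4L\zeta$.
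\item If $\|Y\|_q\ge1/5$, make a \emph{correction}. Put $H=-Y^{q-1}/\nu$, where $\nu$ is a power of two such that $1/2\le\|H\|_F\le1$. Call \textsc{LineSearch}, set $B\gets B(I+sH)$, and let $\hat x$ be the center that it returns.
\item Otherwise, stop if $T\le1/(200d)$, and set $T\gets T/1.01$ if not.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{lemma}\label{lem:count}
Throughout Algorithm~1, $\|X\|_q\le1/4$ and $\hat x$ is a $\zeta$-center of $B$. The algorithm stops after $O(\sqrt d\log^7d)$ rounds.
\end{lemma}

\begin{proof}
The function $r(y)=G(y)-|y|^2$ is $3d^2$-Lipschitz. So initially $|x(B)|\le\frac32d^2$ and $W(B)=2d^{10}I+d^5\,\E[\nabla r(x(B)+Bg)g^T]$. Hence $0$ is a $\zeta$-center and $\|X\|\le\frac32d^{-3}$.

Step 3 replaces $X$ by $1.01X+0.01I$. This raises $\|X\|_q$ by at most $0.03$, from a value at most $1/5+4L\zeta$, and so preserves the invariants. It is executed $O(\log d)$ times.

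Consider a correction, which replaces $X$ by $X+V$ with $V=V_s$. Put $a=\|Y^{q-1}\|_F=\|Y\|_{2q-2}^{q-1}$ and $Y_\tau=Y+\tau V$ for $0\le\tau\le1$. The derivative of $\tr Y_\tau^q$ at $\tau=0$ is $-q\nu\ip HV\le-qa\ip HV$. By H\"older's inequality for Schatten norms, its second derivative is
\[
q\sum_{i+j=q-2}\tr(Y_\tau^iVY_\tau^jV)\le q^2\,\|Y_\tau\|_{2q-4}^{q-2}\,\|V\|_4^2 .
\]
We have $\|Y\|\ge1/10$ and $\|V\|_{2q-4}\le\|V\|_4\le1/(10q)$. Hence
\[
\|Y_\tau\|_{2q-4}^{q-2}\le e\,\|Y\|_{2q-4}^{q-2}\le e\,d^{1/(2q-2)}\|Y\|_{2q-2}^{q-2}\le10\sqrt2\,e\,a\le40a .
\]
By Taylor's theorem and Lemmas~\ref{lem:change} and~\ref{lem:line},
\[
\tr(Y+V)^q\le\tr Y^q-qa\,(1-160qL\delta)\ip HV\le\tr Y^q-qa\delta/16 .
\]
On the other hand, $\tr Y^q\le a\|Y\|_F\le a\sqrt d/3$. So $\tr Y^q$ decreases by at least a $3q\delta/(16\sqrt d)$ fraction of its value, and
\[
\|Y+V\|_q\le\Bigl(1-\frac{3\delta}{16\sqrt d}\Bigr)\|Y\|_q\le\|Y\|_q-\frac{3\delta}{80\sqrt d}.
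\]
Passing from $Y$ to $X$ costs $8L\zeta$, so the correction lowers $\|X\|_q$ by at least $\delta/(30\sqrt d)$.

Thus the invariants are preserved, and there are $O(\sqrt d\log d/\delta)=O(\sqrt d\log^5d)$ corrections. Each takes $O(\log^2d)$ rounds.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:phase}}

Run Algorithm~1. When it stops, $1/(202d)\le T\le1/(200d)$, and $\psi(B)\le F^*+1/160$ by~\eqref{eq:gap}.

\emph{An inner ellipsoid.} For $|y|\le3/4$, the weight $\omega(g)=1+\sqrt{\pi/2}\,|y|\operatorname{sign}\ip gy$ lies in $[0,2]$ and satisfies $\E\omega=1$ and $\E[\omega g]=y$. Jensen's inequality gives $G(x(B)+By)-F^*\le2(\psi(B)-F^*)$. Hence
\begin{equation}\label{eq:inner}
G\le F^*+0.02\quad\text{on }\mathcal E=\hat x+\tfrac12B\Ball .
\end{equation}

\emph{An outer ellipsoid.} In local coordinates, let $v\ne0$ satisfy $h(v)\le\min h+101d$. Put $u=v/|v|$ and $w=u/(6L)$. By Lemma~\ref{lem:smooth}(a), $\ip{\nabla_x\phi(w,I)}{u}\ge1/(12L)$ and $\tr M(w,I)\le2d$. Joint convexity at $(w,I)$ gives, for $|v|\ge1$,
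\[
h(v)=\phi(v,0)\ge\phi(w,I)+\ip{\nabla_x\phi(w,I)}{v-w}-\tr M(w,I)\ge\min h+\frac{|v|-1}{12L}-2d .
\]
So $|v|=O(dL)$. In the original coordinates,
\begin{equation}\label{eq:outer}
\{G\le F^*+\tfrac12\}\subseteq x(B)+O(dL)\,B\Ball .
\end{equation}

\emph{The new frame.} Compute $\hat G$ within $0.01$ of $G(\hat x)$. By~\eqref{eq:inner}, $\hat G-0.03\le F^*\le\hat G+0.01$. If $\hat G\ge-0.4$, then $F^*\ge-1/2$, and the old frame already has gap $\Gamma/2$.

Otherwise put $\theta=\hat G+0.3<0$, so that $F^*\ge\theta-1/2$. By Lemma~\ref{lem:surrogate}(b), on the ellipsoid $\mathcal E'=\{4y/5:y\in\mathcal E\}$ we have
\[
F\le\tfrac45(F^*+0.02)\le F^*+0.22\le\theta .
\]
By Lemma~\ref{lem:surrogate}(a), the set $\{F\le\theta\}$ is contained in the ellipsoid of~\eqref{eq:outer}. This set also contains the center of $\mathcal E'$, so it lies in the dilate of $\mathcal E'$ about that center by a factor $O(dL)\le d^2$. Thus $x_0+A\mathcal E'$ and $t+\Gamma\theta$ form a frame of gap $\Gamma/2$. \qed

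\subsection{Proof of Proposition~\ref{prop:grid}}

Let $\rho=1/\lceil3\eps^{-1/p}\rceil$. We reduce the gap by a factor $3\rho$ in one round. Query $F$ at all points of $\frac{\rho}{2d}\mathbb Z^d\cap d^2\Ball$, with all thresholds in $\rho\mathbb Z\cap[-1,0]$.

Let $y^*$ minimize $F$, and put $z=(1-\rho)y^*$. By convexity, $F\le\min\{0,F^*+\rho\}$ on $z+\rho\Ball$. So the least threshold $\theta_0$ that receives a positive answer lies in $[F^*,F^*+2\rho]$. Put $\theta=\min\{0,\theta_0+\rho\}$ and $K'=\{F\le\theta\}\supseteq z+\rho\Ball$. Let $C$ be the convex hull of the grid points in $K'$, which the queries determine.

For $y\in K'$, the ball of radius $\rho/2$ about $(y+z)/2$ lies in $K'$ and contains the grid cell of its center. Hence $(K'+z)/2\subseteq C\subseteq K'$, and in particular $z\in C$. By John's theorem, $C$ contains an ellipsoid whose $d$-fold dilate contains $C$. Its $3d$-fold dilate then contains $K'$. Since $3d<d^2$, a rational approximation to this ellipsoid, together with $\theta$, gives the new frame. \qed

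\section{Application Specifics}\label{app:applications}

\subsection{Streaming and Distributed Models}

In a stream, one pass computes the counters~\eqref{eq:counter} for a round. An insertion or deletion of $u$ changes each counter by $0$ or $\pm1$. In the distributed models, the coordinating machine sends out the queries and adds up the counters it receives.

All numbers can be kept rational. Every estimate tolerates error $1/\poly(d)$, so by~\eqref{eq:tame} the Gaussian samples and the estimates can be rounded to $O(\log d)$ bits. Each update of $\hat x$, $B$ or the frame is then exact. The numbers produced within a phase have $\poly(d)$ bits, so the final frame has $\poly(d)\log(1/\eps)$ bits. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Solving the MEB and Linear SVM Problems}

For MEB, let $P\subseteq\{-\Delta,\dots,\Delta\}^d$ have optimal radius $r^*$. One linear sketch gives the mean $m$ of $P$. The distance $\varrho=\max_{u\in P}|u-m|$ lies in $[r^*,2r^*]$, and is either $0$ or in $[1/2,2\Delta\sqrt d]$. As in~\cite{CGW25}, we find $\hat\varrho\in[\varrho,2\varrho]$ by testing powers of two. This takes one pass with $O(\log(\Delta d))$ counters, or $O(\log\log(\Delta d))$ passes with one counter. The optimal center lies in the convex hull of $P$, and hence in $K=m+\hat\varrho\Ball$. On $K$, the functions $f_u(x)=|x-u|$ take values in $[0,2\hat\varrho]\subseteq[0,8r^*]$. After rescaling, an $\eps/8$-solution is a $(1+\eps)$-approximate enclosing ball.

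For SVM, the input consists of points $x_i\in[-1,1]^d$ with labels $y_i=\pm1$. The optimal margin $\gamma^*\ge\gamma$ is the maximum of $\min_iy_i(\ip{w}{x_i}-b)$ over $|w|\le1$ and $|b|\le\sqrt d$. Theorem~\ref{thm:main}, with accuracy $\Theta(\eps\gamma/\sqrt d)$, finds $(w,b)$ and a certified margin of at least $(1-\eps/4)\gamma^*$. Dividing $(w,b)$ by that margin gives a feasible separator whose squared norm is at most $1+\eps$ times the optimum.

\subsection{Solving Bounded LP and SDP Problems}

A bounded LP asks to maximize $\ip cx$ over $x\in\Ball$ subject to feasible constraints $\ip{a_i}{x}\le b_i$, where $|c|,|a_i|,|b_i|\le1$. Minimize
\[
\max_i\,\max\{0,\ip{a_i}{x}-b_i\}-\eps\ip cx
\]
to within $\eps^2$. The resulting value is at most $-\eps\,\mathrm{OPT}+\eps^2$. Hence $\ip cx\ge\mathrm{OPT}-\eps$, and no constraint is violated by more than $3\eps$.

For a bounded SDP, use the same objective on the set of positive semidefinite $d\times d$ matrices of trace one. This convex body has dimension less than $d^2$. The objective and constraint matrices have operator norm at most one, so their inner products with any point of it lie in $[-1,1]$.

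\section{Lower Bound Proofs}\label{app:lower}

Two sequences $(a_0,\dots,a_b)$ and $(a'_0,\dots,a'_b)$ \emph{split at step $j$} if $a_j=a'_j$ and $a_{j+1}\ne a'_{j+1}$. Sequences may merge again, and so may split several times.

\begin{definition}
Let $b$ be even and $0<\mu\le1$. A \emph{$(b,d',\mu)$-gadget over $[N]$} is a map $z$ from $[N]^{b+1}$ to the unit ball of $\R^{d'}$, together with a form $Q(x)=x^TJx$, where $J$ is diagonal with entries $\pm1$. We require that for distinct sequences $\alpha,\alpha'$ with the same first entry:
\begin{itemize}
\item $Q(z(\alpha)-z(\alpha'))\ge\mu$ if they split only at even steps;
\item $Q(z(\alpha)-z(\alpha'))\le-\mu$ if they split only at odd steps.
\end{itemize}
\end{definition}

\subsection{From Gadgets to Streams}

\begin{lemma}\label{lem:reduction}
There is an absolute constant $c_0>0$ with the following property. Suppose an $(r,d',\mu)$-gadget over $[N]$ exists with $d'+3\le d$, $r\ge2p+2$ and $\eps\le c_0\mu^2$. Then every $p$-pass algorithm for a problem of Section~\ref{sec:lower} uses $\Omega(N/r^3)-O(\log N)$ bits.
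\end{lemma}

\begin{proof}
For a sequence $\alpha$, let $y_\alpha$ be the unit vector in the direction of $(Q(z(\alpha)),z(\alpha),1)$. Consider the sequences with $a_0=1$ and $a_r$ odd. Alice takes $-y_\alpha$ for each of them that follows $\pi_A$ at all even steps. Bob takes $y_\alpha$ for each of them that follows $\pi_B$ at all odd steps. Let $\alpha^*$ be the true pointer sequence.

If $a_r^*$ is odd, both $y_{\alpha^*}$ and $-y_{\alpha^*}$ are taken. Suppose $a_r^*$ is even, and let $w$ be the unit vector in the direction of $(1,-2Jz(\alpha^*),Q(z(\alpha^*)))$. Before normalization, $y_\alpha$ and $w$ have inner product $Q(z(\alpha)-z(\alpha^*))$, and norms at most $\sqrt3$ and $\sqrt6$. Alice's sequences split from $\alpha^*$ only at odd steps, and Bob's only at even steps. So every vector $y$ that is taken satisfies $\ip yw\ge\gamma:=\mu/5$.

Each of the three problems distinguishes the two cases.
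\begin{itemize}
\item \textbf{MEB.} Insert the vectors $y$. The radius is $1$ in the first case. In the second, the ball of radius $\sqrt{1-\gamma^2}$ about $\gamma w$ contains them all.
\item \textbf{SVM.} Insert $(y,1)$ with label $+1$ and $(-y,-1)$ with label $-1$. The optimal margin is the distance from the origin to the convex hull of the points $(y,1)$. This is $1$ in the first case and at least $\sqrt{1+\gamma^2}$ in the second.
\item \textbf{LP.} Maximize $\tau$ over $(x,\tau)\in\Ball$ subject to $(\tau-\ip yx)/2\le0$ for each $y$. In the first case, every point with violation at most $\eps$ has $\tau\le2\eps$. In the second, the optimum is at least $\gamma/2$.
\end{itemize}
Rounding coordinates toward zero to $O(\log(d/\eps))$ bits preserves antipodal pairs and moves each vector by at most $\eps$. For small $c_0$ the two cases remain distinguishable.

Put Alice's elements before Bob's in the stream. A $p$-pass algorithm with $S$ bits gives a protocol with $2p-1<r-1$ messages and at most $rS$ bits. Now apply Theorem~\ref{thm:pc}.
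\end{proof}

A gadget can be lengthened without adding dimensions, at the cost of accuracy.

\begin{lemma}\label{lem:nest}
A $(b,d',\mu)$-gadget gives an $(mb,d',(\mu/30)^{2m-1})$-gadget for every $m\ge1$.
\end{lemma}

\begin{proof}
Put $\rho=\mu/30$. Cut $\alpha$ into the segments $\alpha^{(i)}=(a_{ib},\dots,a_{(i+1)b})$, and map it to $\frac12\sum_{i=0}^{m-1}\rho^iz(\alpha^{(i)})$. Let $i$ be the first segment in which $\alpha$ and $\alpha'$ differ. The two segments have the same first entry, and their splits keep their parities because $b$ is even. The images differ by $\frac12\rho^i(x+e)$, where $x=z(\alpha^{(i)})-z(\alpha'^{(i)})$ and $|e|\le3\rho$. Since $|x|\le2$, we have $|Q(x+e)-Q(x)|\le15\rho=\mu/2$. So the form has the required sign, and absolute value at least $\rho^{2m-2}\mu/8\ge\rho^{2m-1}$.
\end{proof}

\subsection{A Gadget of Nearly Quadratic Dimension}

\begin{lemma}\label{lem:tree}
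Fix an integer $\lambda\ge1$. For every $N\ge2$ and every power of two $k\ge2$, there is a $(b,d',1/(2b))$-gadget over $[N]$ with
\[
b=k^\lambda,\qquad d'=O_\lambda\bigl((k\log N)^{2\lambda+2}\bigr).
\]
\end{lemma}

\begin{proof}
Take the complete $k$-ary tree of depth $\lambda$ whose leaves, from left to right, are the steps $0,\dots,b-1$. For a node $w$, let $s(w)$ be its leftmost leaf. The \emph{history} of $w$ under a sequence $\alpha$ is the list of the pointers $a_{s(w')}$, as $w'$ runs from the root down to $w$ inclusive. In particular, the history $\sigma_j$ of leaf $j$ ends with $a_j$.

\emph{Labels.} Let $\kappa=\lceil(\lambda+1)\log_2N\rceil$. Assign distinct polynomials over $\mathbb F_k$ of degree less than $\kappa$ to the histories of each length. Index the children of each node by $\mathbb F_k$. Mark the edge from $w$ to its child $i$ with the value at $i$ of the polynomial of the history of $w$. The \emph{label} of a leaf is the list of the $\lambda$ marks on its path from the root.

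\emph{The map.} Let $\xi=1/(8\lambda k\kappa^\lambda)$. For every list $\sigma$ of at most $\lambda+2$ pointers choose a unit vector $v(\sigma)\in\R^m$, such that distinct lists have inner products at most $\xi$ in absolute value. Random sign vectors achieve this with $m=O(\xi^{-2}\lambda\log N)$. The target space has one copy of $\R^m\times\R^m$ for each leaf $j$ and each possible label. On that copy, $Q(x,x')=(-1)^j(|x|^2-|x'|^2)$. For each $j$, the vector $z(\alpha)$ equals
\[
\bigl(v(\sigma_j,a_{j+1}),\,v(\sigma_j)\bigr)
\]
in the copy indexed by $j$ and its label. It is zero elsewhere. The dimension is $2k^{2\lambda}m$, which is as claimed, and $|z(\alpha)|^2=2b$.

\emph{Contribution of a leaf.} Fix distinct $\alpha,\alpha'$ with $a_0=a_0'$. Call a node \emph{good} if its two histories agree, and \emph{bad} otherwise. The root is good, and all descendants of a bad node are bad. A \emph{fork} is a good leaf $j$ with $a_{j+1}\ne a'_{j+1}$. Every fork is a split. The first split is a fork, so the number $\Phi$ of forks is at least $1$.

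If the two labels of $j$ differ, then $j$ contributes $0$ to $Q(z(\alpha)-z(\alpha'))$, because $Q$ vanishes on a pair of unit vectors. If they agree, it contributes
\[
2(-1)^j\bigl(\ip{v(\sigma_j)}{v(\sigma'_j)}-\ip{v(\sigma_j,a_{j+1})}{v(\sigma'_j,a'_{j+1})}\bigr).
\]
A good leaf has equal labels. It contributes $0$ unless it is a fork, in which case it contributes $(-1)^j$ times a number that is at least $2-2\xi$. A bad leaf with equal labels contributes at most $4\xi$ in absolute value.

\emph{Counting bad leaves with equal labels.} At a bad node the two polynomials are distinct, so at most $\kappa$ outgoing edges have equal marks. Thus at most $\kappa^\lambda$ leaves in the subtree of a bad node have equal labels.

Let $w$ be a bad node whose parent $w'$ is good. The sequences agree at position $s(w')$ and differ at position $s(w)$. Let $j\ge s(w')$ be the first step with $a_{j+1}\ne a'_{j+1}$. Then $j<s(w)$, so $j$ is a leaf below $w'$. The nodes on the path from $w'$ to $j$ have their leftmost leaves in $[s(w'),j]$, where the sequences agree. So $j$ is good, and is a fork. Charge $w$ to $j$.

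A fork has $\lambda$ proper ancestors, each with $k$ children, so it is charged at most $\lambda k$ times. Every bad leaf lies in the subtree of some such $w$. Hence at most $\lambda k\kappa^\lambda\Phi$ bad leaves have equal labels, and together they contribute at most $\Phi/2$ in absolute value.

If all splits are at even steps, the total is at least $(2-2\xi-\frac12)\Phi\ge1$. If all are at odd steps, it is at most $-1$. Dividing $z$ by $\sqrt{2b}$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Assume $\eta<1/2$. Choose $\lambda$ with $\lambda/(2\lambda+2)>1/2-\eta/2$, and put $c=\eta/(4\lambda)$ and $N=\lceil2^{10d^c}\rceil$. Since $c<1/(2\lambda+2)$, we can choose a power of two $k=\Theta_\lambda(d^{1/(2\lambda+2)-c})$ for which Lemma~\ref{lem:tree} has $d'\le d-3$. For large $d$, the length $b=k^\lambda$ satisfies
\[
b\ge d^{1/2-3\eta/4},\qquad(60b)^2\le c_0d .
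\]
Let $m$ be the largest integer with $2m-1\le\log_d(1/\eps)$. Since $\eps\le1/d$, we have $m\ge1$ and $m\ge\frac13\log_d(1/\eps)$. Lemma~\ref{lem:nest} gives a gadget of length $r=mb$ and margin $\mu=(60b)^{-(2m-1)}$. We may assume $c_0\le1$, so
\[
c_0\mu^2\ge d^{-(2m-1)}\ge\eps .
\]
For large $d$, every $p\le d^{1/2-\eta}\log(1/\eps)$ satisfies $2p+2\le r$. Also $r\le d\,2^{d^c}$, by the lower bound on $\eps$. Lemma~\ref{lem:reduction} now gives a bound of $\Omega(N/r^3)-O(\log N)\ge2^{d^c}$ bits. \qed

\subsection{Proof of Theorem~\ref{thm:fewpasses}}

Put $\rho=\eps^{1/(50p)}$, $m=\lfloor(d-3)/2\rfloor$ and $r=2p+2$. If $c$ is small enough, then $1/\rho\ge\max\{120,r,1/c_0\}$. By a volume argument, the ball of radius $1/2$ in $\R^m$ contains $N=\lfloor(2\rho)^{-m}\rfloor$ points $v(1),\dots,v(N)$ at pairwise distance at least $\rho$. Define
\[
z(a_0,a_1,a_2)=\bigl(v(a_1),\tfrac\rho2v(a_2)\bigr),\qquad Q(x,x')=|x|^2-|x'|^2 .
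\]
For two sequences that split at step $0$, the form is at least $3\rho^2/4$ on the difference of their images. For two that split at step $1$, it is at most $-\rho^4/4$. So this is a $(2,2m,\rho^4/4)$-gadget.

Lemma~\ref{lem:nest} extends it to length $r$, with margin $\mu=(\rho^4/120)^{2p+1}\ge\rho^{15p}$. Then $c_0\mu^2\ge\rho^{31p}\ge\eps$. Lemma~\ref{lem:reduction} gives a bound of
\[
\Omega(N/r^3)-O(\log N)=\rho^{-\Omega(d)}=(1/\eps)^{\Omega(d/p)}
\]
bits. \qed

\end{document}
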